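\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{convention}{Convention}
\numberwithin{equation}{section}
\newcommand{\gp}[3]{\langle #1|#2\rangle_{#3}}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Every convergence group is a M\"obius group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every convergence action on a compact metrizable space with at least three points is the boundary action of a proper action on a locally finite Gromov hyperbolic graph. Realization theorems were known for uniform actions (Bowditch) and for geometrically finite actions (Yaman). The general case answers a question of M.~Kapovich. We then show that the space carries a Ptolemaic metric whose cross-ratios the group preserves exactly, which extends a theorem of Mineyev from hyperbolic groups to all convergence groups. The freedom to rescale the geometry far from an orbit, which Das, Simmons and Urba\'nski used for cusps, shows that the invariant metrics fall into uncountably many quasisymmetry classes as soon as some point is neither isolated nor conical.
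\end{abstract}
\maketitle

\section{Introduction}

A group that acts properly by isometries on a proper geodesic Gromov hyperbolic space acts on the boundary as a convergence group \cite{Tukia94,Bowditch99}. This paper proves the converse. We assume neither finite generation, nor minimality, nor any form of cocompactness. We also show that the resulting quasi-M\"obius action on the boundary can be made exactly M\"obius, after a change of metric that need not be quasisymmetric.

\begin{convention}
Following \cite{DSU}, we write $A\lesssim_+B$ for $A\le B+C$ and $A\lesssim_\times B$ for $A\le CB$, where $C$ does not depend on the points under consideration. The two-sided versions are $\asymp_+$ and $\asymp_\times$. The symbol $\asymp_{+,\times}$ allows both kinds of error.
\end{convention}

\begin{convention}
$M$ is always a compact metrizable space with at least three points. Metrics on $M$ are required to induce its topology. A connected graph is identified with its vertex set, equipped with the path metric.
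\end{convention}

\subsection{Convergence groups}
Gehring and Martin \cite{GM} introduced convergence groups to capture the dynamics of Kleinian groups in purely topological terms. We use the term in its usual, discrete, sense.

\begin{definition}\label{defconv}
An action of a group $G$ on $M$ by homeomorphisms is a \emph{convergence action} if every sequence of distinct elements of $G$ has a subsequence $(g_n)$ for which there are $a,b\in M$ with $g_n\to a$ uniformly on compact subsets of $M\setminus\{b\}$. We then say that $(g_n)$ \emph{collapses to $a$ away from $b$}. A point $b$ is \emph{conical} if there is such a sequence for which $g_n(b)$ converges to a point other than $a$.
\end{definition}

It is a basic question whether this definition admits anything besides boundary actions. On the circle, every convergence group is conjugate to a Fuchsian group \cite{Tukia88,Gabai,CJ}. On $S^3$ there are convergence groups that are not even conjugate to uniformly quasiconformal groups of the round metric \cite{FS}, so in general the metric has to be constructed. Bowditch \cite{Bowditch98} built a hyperbolic space with boundary $M$ when $M$ is perfect and the action on distinct triples is cocompact. Yaman \cite{Yaman} did so for geometrically finite actions, and Gerasimov \cite{Gerasimov09} showed that cocompactness on distinct pairs implies geometrical finiteness. M.~Kapovich's problem list \cite{Kapovich} asks about the remaining case:
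\begin{quote}
Given a convergence action of $G$ on $M$ with all orbits dense, is there a Gromov hyperbolic space with boundary $M$ to which the action extends as a quasi-action by uniform quasi-isometries?
\end{quote}
A related question appears in \cite[\S1.6]{Gerasimov12}.

The closest earlier result we know of is due to Sun \cite{Sun}, who adapted Bowditch's construction to prove that non-elementary convergence groups are acylindrically hyperbolic. His space need not be proper, the action on it need not be proper, and its boundary accounts in general for only part of $M$; see also \cite{Azemar}. Recent work on geometric infiniteness treats actions on hyperbolic spaces \cite{YY} and general convergence actions \cite{Yang} separately.

\subsection{Main results}
The answer to Kapovich's question is yes, in a stronger form than was asked.

\begin{theorem}\label{thmgraph}
For every convergence action of a group $G$ on $M$, there is a connected, locally finite, Gromov hyperbolic graph $X$ on which $G$ acts by automorphisms, freely on vertices, such that $\partial X$ is equivariantly homeomorphic to $M$.
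\end{theorem}

In particular, the non-elementary convergence groups are exactly the groups that act properly and non-elementarily on proper geodesic hyperbolic spaces.

Visual metrics on $\partial X$ have cross-ratios that $G$ preserves up to a bounded factor. Our second result removes that factor.

\begin{definition}
A metric $D$ on $M$ is \emph{$G$-M\"obius} if the cross-ratio
\[
\frac{D(x,y)D(z,w)}{D(x,z)D(y,w)}
\]
of four distinct points is $G$-invariant. It is \emph{Ptolemaic} if
\[
D(x,y)D(z,w)\le D(x,z)D(y,w)+D(x,w)D(y,z)\qquad\text{for all }x,y,z,w.
\]
Metrics $D,D'$ are \emph{quasisymmetrically equivalent} if there is a homeomorphism $f$ of $[0,\infty)$ such that $D'(z,y)/D'(z,x)\le f\big(D(z,y)/D(z,x)\big)$ for all distinct $x,y,z$.
\end{definition}

\begin{theorem}\label{thmmobius}
For every convergence action of a group $G$ on $M$, there is a Ptolemaic $G$-M\"obius metric on $M$.
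\end{theorem}

For a hyperbolic group acting on its boundary, such metrics were constructed by Mineyev \cite{Mineyev}, building on \cite{MY}; see also Nica and \v Spakula \cite{NS}. Those arguments take place in graphs of bounded valence. In Theorem \ref{thmgraph} the valence cannot be bounded in general, even for geometrically finite actions \cite{DY}. Theorem \ref{thmmobius} applies, for instance, to Bowditch boundaries with arbitrary peripheral subgroups and to nontrivial Floyd boundaries \cite{Karlsson}.

\begin{theorem}\label{thmmany}
If some point of $M$ is neither isolated nor conical for a convergence action of $G$, then the Ptolemaic $G$-M\"obius metrics on $M$ form uncountably many quasisymmetric equivalence classes.
\end{theorem}

For perfect $M$ the hypothesis cannot be weakened. If all points are conical, then the action on distinct triples is cocompact \cite{Tukia98}, and it is well known that there is then only one class.

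\begin{remark}
The idea behind Theorem \ref{thmmany} comes from the work of Das, Simmons and Urba\'nski on Tukia's isomorphism theorem \cite{DSU}. They describe a geometrically finite action by a weighted Cayley metric with infinitely many generators, together with rays running up the cusps, and they compare two actions by rescaling those rays. Their results show that the geometry of the cusps can be changed without changing the topological conjugacy class, although the quasisymmetry class may change.

We treat everything far from an orbit as a cusp and use this freedom in Section \ref{secmany}. For Theorem \ref{thmgraph} we measure distance by counting nested annuli, a method due to Bowditch \cite{Bowditch98}. The new ingredient is a system with, in general, infinitely many orbits of annuli, each so thick for its own location that no two annuli cross. For Theorems \ref{thmmobius} and \ref{thmmany} we assign a speed $\alpha_n$ to each depth $n$. The new distance need not be quasi-isometric to the old one, so, as in \cite[\S3.2]{DSU}, we identify the boundaries by comparing Gromov products.
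\end{remark}

The following question is left open.

\begin{problem}
Which convergence actions admit a doubling $G$-M\"obius metric?
\end{problem}

{\bf Outline.} Section \ref{secback} collects the facts about hyperbolic spaces that we need. Theorem \ref{thmgraph} is proved in Section \ref{secgraph}, Theorem \ref{thmmobius} in Section \ref{secmobius}, and Theorem \ref{thmmany} in Section \ref{secmany}.

\section{Background}\label{secback}

\subsection{Hyperbolic spaces}
In a metric space $Y$, put $\gp pqv=\frac12[d(v,p)+d(v,q)-d(p,q)]$. This is $1$-Lipschitz in each variable, and
\begin{equation}\label{eqbase}
\gp pqv=d(v,m)+\gp pqm-\gp vpm-\gp vqm .
\end{equation}
The space is \emph{hyperbolic} if it satisfies Gromov's inequality $\gp xzw\gtrsim_+\min(\gp xyw,\gp yzw)$.

Fix $o\in Y$. A \emph{Gromov sequence} is a sequence $(p_n)$ with $\gp{p_n}{p_k}o\to\infty$. Two of them are equivalent if $\gp{p_n}{q_k}o\to\infty$, and $\partial Y$ is the set of classes. Gromov products extend to $\partial Y$ by taking limits, with a bounded ambiguity. The boundary is metrizable, and $\xi_n\to\xi$ if and only if $\gp{\xi_n}\xi o\to\infty$. See \cite{Vaisala}.

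\begin{proposition}[{\cite[III.H.1]{BH}, \cite[Chapter 2]{GH}}]\label{proptree}
In a connected hyperbolic graph the following hold, for any choice of geodesics.
\begin{itemize}
\item[(i)] $d(v,[p,q])\asymp_+\gp pqv$.
\item[(ii)] The vertex of $[o,p]$ at distance $\lfloor\gp pqo\rfloor$ from $o$ is at bounded distance from $[o,q]$ and from $[p,q]$. We call it a \emph{center} of $(o,p,q)$.
\item[(iii)] Suppose that $d(p_1,p_2)+d(q_1,q_2)$ is the smallest of the three sums obtained by splitting $p_1,p_2,q_1,q_2$ into pairs. Then there are vertices $x,y$ with $\gp{p_1}{p_2}x\asymp_+0\asymp_+\gp{q_1}{q_2}y$ and
\[
d(p_i,q_j)\asymp_+d(p_i,x)+d(x,y)+d(y,q_j)\qquad(i,j=1,2).
\]
\end{itemize}
\end{proposition}

\subsection{Quasi-isometries}
The next statement is standard for geodesic targets \cite[III.H.1.7, III.H.1.9]{BH}. The general case follows because every hyperbolic space embeds isometrically in a geodesic one \cite[Theorem 4.1]{BS}.

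\begin{proposition}\label{propqi}
Let $\iota$ be a quasi-isometric embedding of a connected graph $X$ in a hyperbolic metric space $Y$. Then $X$ is hyperbolic and $\gp{\iota p}{\iota q}{\iota v}\asymp_{+,\times}\gp pqv$. If $\iota$ has cobounded image, it therefore induces a homeomorphism $\partial X\to\partial Y$.
\end{proposition}

\subsection{Visual metametrics}
\begin{proposition}[{\cite[\S5]{Vaisala}}]\label{propvisual}
Let $Y$ be hyperbolic. For $\lambda>0$ put
\[
\rho_v(p,q)=\inf\Big\{\sum_{i=1}^k e^{-\lambda\gp{p_{i-1}}{p_i}v}: k\ge1,\ p_0=p,\ p_k=q\Big\}.
\]
If $\lambda$ is small enough, then $\frac12e^{-\lambda\gp pqv}\le\rho_v(p,q)\le e^{-\lambda\gp pqv}$ for all $v,p,q\in Y$.
\end{proposition}

By its definition, $\rho_v$ is symmetric and satisfies the triangle inequality, and $\rho_{gv}(gp,gq)=\rho_v(p,q)$ for every isometry $g$.

\subsection{Collapsing sequences}
Let $M'$ be the set of non-isolated points of $M$. If $(g_n)$ collapses to $a$ away from $b$, then $a\in M'$, because two distinct points of $M\setminus\{b\}$ have distinct images tending to $a$. Also $(g_n^{-1})$ collapses to $b$ away from $a$, so $b\in M'$.

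We will use one standard fact about proper actions on locally finite hyperbolic graphs (cf.\ \cite{Bowditch99}). If infinitely many vertices of a geodesic ray lie within a fixed distance of an orbit, then the endpoint of the ray is conical.

\section{Proof of Theorem \ref{thmgraph}}\label{secgraph}

Fix a convergence action of $G$ on $M$ and an arbitrary metric $\sigma$ on $M$. We first construct a graph with boundary $M'$. Isolated points are dealt with at the end.

\subsection{A system of annuli without crossings}
An \emph{annulus} is an ordered pair $A=(A^-,A^+)$ of disjoint nonempty open subsets of $M$ whose union is not $M$. Write $A<B$ if $A^+\cup B^-=M$. This implies $A^-\subset B^-$ and $B^+\subset A^+$, so the relation is transitive. Two annuli \emph{cross} if each of $A^-,A^+$ meets each of $B^-,B^+$.

With diameters and distances between sets taken in $\sigma$, define
\[
S(A)=\sup_{g\in G}\min(\diam gA^-,\diam gA^+),\qquad W(A)=\sup_{g\in G}\sigma(gA^-,gA^+),
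\]
and let
\[
\cA=\{A: S(A)<W(A)\}.
\]
This collection is invariant under $G$ and under interchanging $A^-$ with $A^+$. A \emph{chain} is a sequence $A_1<\dots<A_n$ in $\cA$.

\begin{lemma}\label{lemannuli}\
\begin{itemize}
\item[(i)] No two members of $\cA$ cross.
\item[(ii)] If $U$ is a neighborhood of $a\in M'$, then some $A\in\cA$ satisfies $a\in A^+$ and $A^-\cup U=M$.
\item[(iii)] For each $\varepsilon>0$, the chains $A_1<\dots<A_n$ with $\diam A_1^-\ge\varepsilon$ and $\diam A_n^+\ge\varepsilon$ have bounded length.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $A$ and $B$ cross, then for every $g$ both $gA^-$ and $gA^+$ have diameter at least $\sigma(gB^-,gB^+)$. Thus $S(A)\ge W(B)$, and likewise $S(B)\ge W(A)$. For $A,B\in\cA$ this gives the contradiction
\[
S(A)\ge W(B)>S(B)\ge W(A)>S(A).
\]

(ii) Choose $r>0$ so small that $A^-=\{x:\sigma(a,x)>r\}$ is nonempty and $A^-\cup U=M$. Let $U_t$ be the open ball of radius $t$ about $a$. Since $a$ is not isolated, $A_t=(A^-,U_t)$ is an annulus with $W(A_t)\ge r/2$ for all small $t$.

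If none of these annuli is in $\cA$, there are $t_n\to0$ and $g_n\in G$ such that $g_nA^-$ and $g_nU_{t_n}$ both have diameter at least $r/4$. By continuity no element of $G$ occurs infinitely often in $(g_n)$. So we may assume that $(g_n)$ collapses away from some point $b$. If $b\ne a$ then $\diam g_nU_{t_n}\to0$, and if $b=a$ then $\diam g_nA^-\to0$. Both are contradictions.

(iii) We claim that there is $\eta>0$ such that $\sigma(A^-,A^+)\ge\eta$ whenever $A\in\cA$ and both $A^\pm$ have diameter at least $\varepsilon$. Otherwise there are such annuli $B_k$, and points $u_k\in B_k^-$ and $v_k\in B_k^+$ with a common limit $a$. Necessarily $a\in M'$. Apply (ii) to the ball of radius $\varepsilon/3$ about $a$ to obtain $A\in\cA$. Neither of the sets $B_k^\pm$ fits in that ball, so both meet $A^-$. For large $k$ both also meet $A^+$. This contradicts (i) and proves the claim.

The claim applies to every member of a chain as in (iii). Choose $c_i\notin A_i^-\cup A_i^+$. For $i<j<k$ we have $c_i\in A_j^-$ and $c_k\in A_j^+$. Hence $c_1,c_3,c_5,\dots$ are $\eta$-separated, and compactness bounds their number.
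\end{proof}

\subsection{The space of triples}
The counting arguments in this subsection are modeled on \cite{Bowditch98}. Say that a triple $\theta\in M^3$ \emph{lies in} $U\subset M$ if at least two of its coordinates belong to $U$. We identify $x\in M$ with $(x,x,x)$. Two facts will be used repeatedly:
\begin{itemize}
\item If $U\cup V=M$, then every triple lies in $U$ or in $V$.
\item If some triple lies in both $U$ and $V$, then $U\cap V\neq\emptyset$.
\end{itemize}

Let $K,K'\subset M^3$ be finite and nonempty. A chain $A_1<\dots<A_n$ \emph{separates} $K$ from $K'$ if all members of $K$ lie in $A_1^-$ and all members of $K'$ lie in $A_n^+$. Let $(K|K')\in\{0,1,\dots,\infty\}$ be the supremum of the lengths of such chains. This number is symmetric and $G$-invariant, and it does not increase when $K$ or $K'$ is enlarged. We denote unions by juxtaposition.

\begin{lemma}\label{lemcount}
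For all $x,y,z,w\in M^3$ and all $K,K'$:
\begin{itemize}
\item[(a)] $(K|K')\le(K|K'z)+(Kz|K')+1$;
\item[(b)] $(x|y)\ge(x|yz)+(xz|y)-2$;
\item[(c)] $(w|xz)\ge\min\big((w|xy),(w|yz)\big)-1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $A_1<\dots<A_n$ separate $K$ from $K'$. Let $i$ be the last index such that $z$ lies in $A_i^+$, or $0$ if there is none. If $i+2\le n$, then $z$ lies in $A_{i+2}^-$. Hence $(K|K'z)\ge i$ and $(Kz|K')\ge n-i-1$.

(b) Let $A_1<\dots<A_m$ separate $x$ from $yz$, and let $B_1<\dots<B_n$ separate $xz$ from $y$. Each chain separates $x$ from $y$, so we may assume $m,n\ge2$. The triples $x,y,z$ show that $A_m^-\cap B_1^-$, $A_m^+\cap B_1^+$ and $A_m^+\cap B_1^-$ are nonempty. Therefore $A_m^-\cap B_1^+=\emptyset$. A point outside $A_{m-1}^+\cup B_2^-$ would belong to this intersection, so $A_{m-1}<B_2$. The chain $A_1<\dots<A_{m-1}<B_2<\dots<B_n$ separates $x$ from $y$.

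(c) By (a),
\[
(w|xy)\le(w|xz)+(wz|xy)+1,\qquad (w|yz)\le(w|xz)+(wx|yz)+1.
\]
An annulus separating $wz$ from $xy$ would cross one separating $wx$ from $yz$. So $(wz|xy)=0$ or $(wx|yz)=0$.
\end{proof}

Let $\Theta\subset M^3$ be the set of triples with distinct coordinates. For $x,y\in\Theta$, the number $(x|y)$ is finite by Lemma \ref{lemannuli}(iii). Put $d(x,y)=(x|y)+1$ for $x\neq y$, and $d(x,x)=0$. By (a), this is a $G$-invariant metric. By (a) and (b), $d(x,y)\asymp_+(x|yz)+(y|xz)$, and hence
\begin{equation}\label{eqgp}
\gp xyz\asymp_+(z|xy)\qquad(x,y,z\in\Theta).
\end{equation}
Thus $\Theta$ is hyperbolic by (c).

\begin{lemma}\label{lemrough}
Any $x,y\in\Theta$ are joined by a sequence $x=\tau_1,\dots,\tau_n=y$ in $\Theta$, with $n\ge2$, such that $d(\tau_i,\tau_j)\asymp_+|i-j|$.
\end{lemma}

\begin{proof}
If $(x|y)\le2$, take the sequence $x,y$. Otherwise let $A_1<\dots<A_n$ be a longest chain separating $x$ from $y$. Choose $a\in A_1^-$, $b\in A_n^+$ and $c_i\notin A_i^-\cup A_i^+$. Put $\tau_1=x$, $\tau_n=y$, and $\tau_i=(a,b,c_i)\in\Theta$ for $1<i<n$. Then $\tau_i$ lies in $A_k^+$ for $k<i$ and in $A_k^-$ for $k>i$. So for $i<j$,
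\begin{equation}\label{eqlower}
(\tau_i|\tau_j)\ge j-i-1,\qquad (x|\tau_i\tau_j)\ge i-1 .
\end{equation}

Suppose that $1<i<n$ and that $B\in\cA$ separates $xy$ from $\tau_i$. Then $B^-$ meets both sides of every $A_k$. If $a\in B^+$, then $B^+$ also contains $b$ or $c_i$, so $B$ crosses $A_1$. Otherwise $b,c_i\in B^+$, and $B$ crosses $A_n$. Both are impossible, so $(xy|\tau_i)=0$.

By \eqref{eqgp}, $d(x,\tau_i)+d(\tau_i,y)\asymp_+n$. The first inequality of \eqref{eqlower} now gives $d(x,\tau_i)\asymp_+i$. The second gives
\[
d(\tau_i,\tau_j)=d(x,\tau_i)+d(x,\tau_j)-2\gp{\tau_i}{\tau_j}x\lesssim_+j-i.\qedhere
\]
\end{proof}

Fix $o\in\Theta$. For $\theta_n\in\Theta$ and $a\in M$, write $\theta_n\to a$ if $\theta_n$ eventually lies in each neighborhood of $a$. The points $a$ that occur as such limits are exactly the points of $M'$.

\begin{lemma}\label{lemproper}\
\begin{itemize}
\item[(i)] For $a\in M'$ and $N\ge1$ there is an open set $U\ni a$ such that $(o|K)\ge N$ whenever all members of $K$ lie in $U$.
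\item[(ii)] Every ball in $\Theta$ is a finite union of sets of diameter at most $1$.
\item[(iii)] For every $r$, only finitely many $g\in G$ satisfy $d(o,go)\le r$.
\item[(iv)] $\partial\Theta$ is equivariantly homeomorphic to $M'$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{lemannuli}(ii) to a neighborhood of $a$ that omits two coordinates of $o$. This gives $A_1$ separating $o$ from $a$. Applying it to $A_k^+$ gives $A_{k+1}>A_k$ with $a\in A_{k+1}^+$. Take $U=A_N^+$.

(ii) Consider the ball of radius $r$ about $o$, with $r$ an integer, and let $N=2r+3$. Cover $M$ by finitely many sets, each of which is an isolated point or a set $U$ as in (i). Let $\theta,\theta'$ be triples in the ball whose $i$th coordinates belong to a common member of the cover, for each $i=1,2,3$. It suffices to show that $(\theta|\theta')=0$.

Suppose that $A\in\cA$ separates $\theta$ from $\theta'$. For some $i$, the $i$th coordinates $x,x'$ satisfy $x\in A^-$ and $x'\in A^+$. In particular $x\ne x'$, so $(o|xx')\ge N$. Two applications of Lemma \ref{lemcount}(a) give
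\[
N\le(o|xx')\le(o|\theta)+(o|\theta')+(\theta\theta'|xx')+2\le 2r+2+(\theta\theta'|xx').
\]
So some member of $\cA$ separates $\theta\theta'$ from $xx'$. It crosses $A$, a contradiction.

(iii) If $(g_n)$ collapses to $a$, then $g_no\to a$, so $d(o,g_no)\to\infty$ by (i).

(iv) Suppose $\theta_n\to a$ and $\theta_k'\to a'$. By (i), $(o|\theta_na)$ and $(o|\theta'_ka')$ tend to infinity, and $(o|aa')=\infty$ if $a=a'$. If $a\ne a'$, then $(o|aa')<\infty$ by Lemma \ref{lemannuli}(iii). Lemma \ref{lemcount}(c) now shows that $(o|\theta_n\theta_k')\to\infty$ in the first case, and that $(o|\theta_n\theta'_k)$ is eventually within $2$ of $(o|aa')$ in the second. By \eqref{eqgp}, the rule $a\mapsto[(\theta_n)]$ is a well defined equivariant injection $M'\to\partial\Theta$, under which $\gp a{a'}o\asymp_+(o|aa')$. It is continuous by (i).

If $(\theta_n)$ is any Gromov sequence, then $d(o,\theta_n)\to\infty$. By Lemma \ref{lemannuli}(iii), the least distance between two coordinates of $\theta_n$ tends to $0$. So a subsequence converges to a point of $M'$, and our map is onto. Since $M'$ is compact, it is a homeomorphism.
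\end{proof}

\subsection{Completion of the proof}
Let $\Delta\subset\Theta$ be maximal subject to $d(G\theta,G\theta')\ge2$ for distinct $\theta,\theta'\in\Delta$. Every point of $\Theta$ is within distance $1$ of $G\Delta$. Let $X=G\times\Delta$, with $G$ acting by left multiplication on the first factor, and let $\iota(g,\theta)=g\theta$.

A set of diameter at most $1$ meets $G\theta$ for at most one $\theta\in\Delta$. By Lemma \ref{lemproper}(ii) and (iii), bounded subsets of $\Theta$ therefore have finite preimages under $\iota$.

Let $C$ be the implied constant in Lemma \ref{lemrough}. Join two distinct points of $X$ by an edge if their images are at distance at most $C+3$. The resulting graph is locally finite. Moving the interior points of the sequence in Lemma \ref{lemrough} to nearby points of $G\Delta$ shows that $X$ is connected and that
\[
\frac{d(\iota p,\iota q)}{C+3}\le d_X(p,q)\le d(\iota p,\iota q)+C .
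\]
By Proposition \ref{propqi} and Lemma \ref{lemproper}(iv), $X$ is hyperbolic and $\partial X$ is equivariantly homeomorphic to $M'$.

It remains to treat isolated points. List them as $x_1,x_2,\dots$ and form the compact space
\[
\widehat M=(M\times\{0\})\cup\{(x_j,\tfrac1{jk}):j,k\ge1\}\subset M\times[0,1],
\]
where $j$ ranges over the indices in the list. The non-isolated points of $\widehat M$ are exactly those of $M\times\{0\}$. Extend the action by setting $g(x_j,\frac1{jk})=(x_l,\frac1{lk})$ when $gx_j=x_l$.

The fibers of $\widehat M\to M$ over isolated points are open, and $G$ permutes them by homeomorphisms. The fiber over $a\in M'$ is a single point, so the preimages of neighborhoods of $a$ form a neighborhood basis at $(a,0)$. Hence $G$ acts by homeomorphisms. The two points associated with a collapsing sequence belong to $M'$, so such a sequence also collapses on $\widehat M$. Applying the construction above to $\widehat M$ gives a graph with boundary $M$. \qed

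\section{Proof of Theorem \ref{thmmobius}}\label{secmobius}

Let $X$ be the graph given by Theorem \ref{thmgraph}, with path metric $d$, and identify $\partial X$ with $M$. Fix a vertex $o$, and call $h(v)=d(v,Go)$ the \emph{depth} of $v$. There are only finitely many $G$-orbits of each depth. Fix \emph{speeds} $\alpha_0,\alpha_1,\dots$ satisfying
\begin{equation}\label{eqspeeds}
0<\alpha_n\le1,\qquad\sum_n\alpha_n=\infty .
\end{equation}
The choice $\alpha_n=1$ suffices for Theorem \ref{thmmobius}; other choices are used in Section \ref{secmany}. Implied constants do not depend on the speeds.

We will build a $G$-invariant function $L(p,q)$ that satisfies the four-point condition of a tree up to an exponentially small error. Estimates of this type go back to \cite{MY}. The difficulty here is to make them independent of the valence.

\subsection{Measuring subsets of tubes}
Fix $\lambda$ as in Proposition \ref{propvisual}, and put
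\[
\phi_{pq}(v)=\min\big(1,\max(0,4\rho_v(p,q)-1)\big).
\]
Then $\phi_{pq}=\phi_{qp}$, and the triangle inequality for $\rho_v$ gives
\begin{equation}\label{eqholder}
|\phi_{pq}(v)-\phi_{p'q}(v)|\le4e^{-\lambda\gp p{p'}v}.
\end{equation}
By Propositions \ref{proptree}(i) and \ref{propvisual}, there is an integer $\kappa\ge1$ with the following property. For every geodesic $[p,q]$, the function $\phi_{pq}$ equals $1$ on $[p,q]$ and vanishes outside its closed $\kappa$-neighborhood. We call this neighborhood the \emph{tube} of the geodesic.

Call two distinct vertices \emph{linked} if they have the same depth and are at distance at most $6\kappa$. The \emph{clusters} of a finite set $Y\subset X$ are its connected components for this relation. Each cluster $Z$ has a depth $h(Z)$. Writing $B(v,r)$ for closed balls, define
\begin{equation}\label{eqF}
F(Y)=\sum_{v\in Y}\frac{\alpha_{h(v)}}{\#B(v,2\kappa)}+\sum_{Z\text{ a cluster of }Y}\alpha_{h(Z)}.
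\end{equation}
The first sum records progress made at bounded depth. It can be negligible where the valence is large. The second records changes of depth, whatever the valence. For finitely supported $\phi:X\to[0,1]$ let
\[
I(\phi)=\int_0^1F(\{\phi>c\})\,dc,\qquad\text{and put}\qquad L(p,q)=I(\phi_{pq}).
\]
The function $L$ is symmetric, nonnegative and $G$-invariant. The contribution of the second sum is a degree zero total persistence, and Lemma \ref{lemlip} below is an elementary relative of the stability theorem of \cite{CEH}.

When working in the tube $T$ of a geodesic $z_0,\dots,z_k$, we choose for each $v\in T$ a \emph{position} $\pi(v)$ with $d(v,z_{\pi(v)})\le\kappa$. Then
\begin{equation}\label{eqpos}
\big|\,d(u,v)-|\pi(u)-\pi(v)|\,\big|\le2\kappa\qquad(u,v\in T).
\end{equation}
In particular, the positions of linked vertices differ by at most $8\kappa$. Write $\alpha_T=\max_{v\in T}\alpha_{h(v)}$.

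\begin{lemma}\label{lemlocal}
Let $Y$ be a subset of a tube, and let $P,Q\subset Y$ satisfy $d(P,Q)>18\kappa$. Then
\[
F(Y)+F(Y\setminus(P\cup Q))=F(Y\setminus P)+F(Y\setminus Q).
\]
\end{lemma}

\begin{proof}
The identity is clear for the first sum in \eqref{eqF}. For the second, we may assume that all vertices of $Y$ have the same depth. Order $Y$ by position, breaking ties arbitrarily. For $Y'\subset Y$, call $v\in Y'$ \emph{terminal} if there is no linked pair $u,u'\in Y'$ with $u\le v<u'$.

Suppose that $v$ is not terminal, as witnessed by $u,u'$, and let $v'$ be its successor in $Y'$. We claim that $v$ and $v'$ are in the same cluster of $Y'$. If they are not linked, then $\pi(v')-\pi(v)>4\kappa$ by \eqref{eqpos}. Since $\pi(u')-\pi(u)\le8\kappa$, both $\pi(v)-\pi(u)$ and $\pi(u')-\pi(v')$ are less than $4\kappa$. So $v$ is equal or linked to $u$, and $v'$ is equal or linked to $u'$. This proves the claim.

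Consequently the clusters of $Y'$ are the successive intervals ending at its terminal vertices, and there are as many clusters as terminal vertices. Whether a given $v$ is a terminal vertex of $Y'$ depends only on the intersection of $Y'$ with $\{u:|\pi(u)-\pi(v)|\le8\kappa\}$. This set has diameter at most $18\kappa$, so it misses $P$ or $Q$. Thus each $v$ contributes equally to the two sides of the identity.
\end{proof}

\begin{lemma}\label{lemlip}
Let $\phi,\psi:X\to[0,1]$.
\begin{itemize}
\item[(i)] If both are supported in the tube $T$ of $z_0,\dots,z_k$, then
\[
|I(\phi)-I(\psi)|\lesssim_\times\alpha_T\sum_{i=0}^k\ \max_{B(z_i,\kappa)}|\phi-\psi|.
\]
\item[(ii)] Suppose that each is supported in some tube, and that there are $m\in X$ and $t>0$ with $|\phi(v)-\psi(v)|\le te^{-\lambda d(v,m)}$ for all $v$. Then $|I(\phi)-I(\psi)|\lesssim_\times t$.
\end{itemize}
\end{lemma}

\begin{proof}
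(i) If $v\in B(z_i,\kappa)$, then $B(z_i,\kappa)\subset B(v,2\kappa)$. So the weights in the first sum of \eqref{eqF} add up to at most $\alpha_T$ on $B(z_i,\kappa)$. This gives the estimate for that sum.

For the second sum, divide $T$ into \emph{cells}, each consisting of the vertices with a given position and a given depth. There are at most $2\kappa+1$ cells at each position, and distinct vertices of one cell are linked. For $Y\subset T$, form a graph $\Gamma(Y)$ whose vertices are the cells meeting $Y$. Join two cells $E,E'$ if some vertex of $Y\cap E$ is linked to some vertex of $Y\cap E'$. The components of $\Gamma(Y)$ correspond to the clusters of $Y$, and each cell has a bounded number of possible neighbors.

Adding or removing an edge or an isolated vertex changes the weighted number of components by at most $\alpha_T$. So the second sums for $Y$ and $Y'$ differ by at most $\alpha_T$ times the number of vertices and edges that belong to exactly one of $\Gamma(Y)$ and $\Gamma(Y')$.

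A cell $E$ is present in $\Gamma(\{\phi>c\})$ if and only if $c<\max_E\phi$. A possible edge $EE'$ is present if and only if
\[
c<\max\{\min(\phi(u),\phi(u')):u\in E\text{ and }u'\in E'\text{ are linked}\}.
\]
Replacing $\phi$ by $\psi$ moves these thresholds by at most $\max_E|\phi-\psi|$ and $\max_{E\cup E'}|\phi-\psi|$, respectively. Integrating over $c$ proves (i).

(ii) Compare each function with $\min(\phi,\psi)$, using (i). If $z_j$ is a vertex of a geodesic nearest to $m$, then $d(z_i,m)\ge|i-j|/2$. So $\sum_ie^{-\lambda d(z_i,m)}$ is uniformly bounded.
\end{proof}

\subsection{The four-point estimate}

\begin{lemma}\label{lemL}\
\begin{itemize}
\item[(i)] $L(p,q)\lesssim_\times\alpha_T\,(d(p,q)+1)$, where $T$ is the tube of any geodesic $[p,q]$.
\item[(ii)] $L(o,v)\to\infty$ as $d(o,v)\to\infty$.
\item[(iii)] If $\gp pqz\asymp_+0$, then $L(p,q)\asymp_+L(p,z)+L(z,q)$.
\end{itemize}
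\end{lemma}

\begin{proof}
(i) Take $\psi=0$ in Lemma \ref{lemlip}(i).

(ii) For $c<1$, the set $\{\phi_{ov}>c\}$ contains a geodesic $[o,v]$. Fix $n$. If this geodesic reaches depth $n$, it visits each of the depths $0,\dots,n$, so $L(o,v)\ge\alpha_0+\dots+\alpha_n$. Otherwise $L(o,v)\ge\varepsilon_nd(o,v)$, where $\varepsilon_n>0$ is the least of the finitely many weights that the first sum of \eqref{eqF} gives to vertices of depth at most $n$. The assertion follows from \eqref{eqspeeds}.

(iii) If $p,p'$ are adjacent, then $\gp p{p'}v\ge d(v,p)-1$. So $L(p,q)\asymp_+L(p',q)$ by \eqref{eqholder} and Lemma \ref{lemlip}(ii). By Proposition \ref{proptree}(i), we may therefore assume that $z=z_j$ lies on a geodesic $p=z_0,\dots,z_k=q$.

Let $\psi^-$ and $\psi^+$ be the restrictions of $\phi_{pq}$ to the positions less than $j-10\kappa$ and greater than $j+10\kappa$, extended by zero. Lemma \ref{lemlocal} gives $I(\psi^-+\psi^+)=I(\psi^-)+I(\psi^+)$. The function $\phi_{pq}-\psi^--\psi^+$ is supported in $B(z,11\kappa)$, so
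\[
L(p,q)\asymp_+I(\psi^-)+I(\psi^+).
\]
Next, $|\phi_{pz}(v)-\psi^-(v)|\lesssim_\times e^{-\lambda d(v,z)}$ for all $v$. If $\pi(v)<j-10\kappa$, this follows from \eqref{eqholder}, because $\gp zqv\ge d(v,z)-2\kappa$. If $\pi(v)>j+10\kappa$ or $v$ is outside the tube, both functions vanish. The remaining vertices lie in $B(z,11\kappa)$. By Lemma \ref{lemlip}(ii), $I(\psi^-)\asymp_+L(p,z)$. Likewise $I(\psi^+)\asymp_+L(z,q)$.
\end{proof}

Take any four vertices, not necessarily distinct. Label them and choose $x,y$ as in Proposition \ref{proptree}(iii). Put $\beta=d(x,y)$ and
\begin{gather*}
\Sigma_1=L(p_1,p_2)+L(q_1,q_2),\\
\Sigma_2=L(p_1,q_1)+L(p_2,q_2),\qquad\Sigma_3=L(p_1,q_2)+L(p_2,q_1).
\end{gather*}

\begin{lemma}\label{lemfour}
There is a constant $C>0$, independent of the four vertices, such that
\[
-C\le\Sigma_k-\Sigma_1\le C(\beta+1)\quad(k=2,3),\qquad|\Sigma_2-\Sigma_3|\le Ce^{-\lambda\beta/2}.
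\]
\end{lemma}

\begin{proof}
By Lemma \ref{lemL}(iii), $L(p_i,q_j)\asymp_+L(p_i,x)+L(x,y)+L(y,q_j)$. In the same way $L(p_1,p_2)$ splits at $x$ and $L(q_1,q_2)$ splits at $y$. Hence
\[
\Sigma_2\asymp_+\Sigma_3\asymp_+\Sigma_1+2L(x,y).
\]
Together with Lemma \ref{lemL}(i), this proves the first assertion. It also proves the second when $\beta$ is bounded, so we may assume that $\beta$ exceeds a large constant.

Let $m$ be a middle vertex of $[x,y]$. Then
\[
\gp{p_i}{q_j}m\asymp_+0,\qquad\gp{p_1}{p_2}m\asymp_+\beta/2\asymp_+\gp{q_1}{q_2}m.
\]
For a constant $r$ to be chosen, partition $X$ into $X^0=B(m,r)$,
\[
X^-=\{v\notin X^0:\gp v{p_1}m\ge\gp v{q_1}m\},
\]
and the remainder $X^+$. For $v\in X^-$, Gromov's inequality gives $\gp v{q_1}m\asymp_+0$. Since $\gp{q_1}{q_2}m$ is large, a second application gives $\gp v{q_2}m\asymp_+0$. Arguing in the same way on $X^+$, we obtain
\begin{equation}\label{eqsides}
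\gp v{q_j}m\asymp_+0\quad(v\in X^-),\qquad\gp v{p_i}m\asymp_+0\quad(v\in X^+),
\end{equation}
with constants independent of $r$.

Let $T_{ij}$ be the tube of a geodesic $[p_i,q_j]$. If $v\in T_{ij}\cap X^-$, then $\gp{p_i}{q_j}v\le\kappa$. So \eqref{eqbase} and \eqref{eqsides} give $\gp v{p_i}m\gtrsim_+d(v,m)>r$. By the second half of \eqref{eqsides} and the Lipschitz property of Gromov products, $d(v,X^+)\gtrsim_+r$. We fix $r$ so large that
\begin{equation}\label{eqapart}
d(T_{ij}\cap X^-,X^+)>18\kappa .
\end{equation}

Write $\phi_{ij}=\phi_{p_iq_j}$, and define
\[
\psi_{ij}=\begin{cases}
\min(\phi_{i1},\phi_{i2})&\text{on }X^-,\\
\min(\phi_{11},\phi_{12},\phi_{21},\phi_{22})&\text{on }X^0,\\
\min(\phi_{1j},\phi_{2j})&\text{on }X^+.
\end{cases}
\]
Since $\psi_{ij}\le\phi_{ij}$, this function is supported in $T_{ij}$. By \eqref{eqbase}, \eqref{eqsides} and the boundedness of $X^0$,
\begin{align*}
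\gp{q_1}{q_2}v&\gtrsim_+d(v,m)+\beta/2\qquad(v\in X^-\cup X^0),\\
\gp{p_1}{p_2}v&\gtrsim_+d(v,m)+\beta/2\qquad(v\in X^0\cup X^+).
\end{align*}
So \eqref{eqholder} yields $|\phi_{ij}(v)-\psi_{ij}(v)|\lesssim_\times e^{-\lambda\beta/2}e^{-\lambda d(v,m)}$ for all $v$. By Lemma \ref{lemlip}(ii),
\begin{equation}\label{eqclose}
|L(p_i,q_j)-I(\psi_{ij})|\lesssim_\times e^{-\lambda\beta/2}.
\end{equation}

By \eqref{eqapart}, Lemma \ref{lemlocal} applies to each set $Y=\{\psi_{ij}>c\}$, with $P=Y\cap X^-$ and $Q=Y\cap X^+$. It gives
\[
I(\psi_{ij})=I(\psi_{ij}1_{X^-\cup X^0})+I(\psi_{ij}1_{X^0\cup X^+})-I(\psi_{ij}1_{X^0}).
\]
The first term is independent of $j$, the second of $i$, and the third of both. Hence
\[
I(\psi_{11})+I(\psi_{22})=I(\psi_{12})+I(\psi_{21}),
\]
and \eqref{eqclose} finishes the proof.
\end{proof}

\subsection{Completion of the proof}
We turn the exponential estimate into an exact inequality by rescaling, as in \cite{NS}. Choose $s>0$ with $sC=\min(1,\lambda)/2$. Since $e^{sC}\le2$, Lemma \ref{lemfour} gives $e^{s\Sigma_1}\le e^{s\Sigma_2}+e^{s\Sigma_3}$. By the mean value theorem it also gives
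\[
|e^{s\Sigma_2}-e^{s\Sigma_3}|\le sCe^{-\lambda\beta/2}e^{sC(\beta+1)}e^{s\Sigma_1}\le e^{s\Sigma_1}.
\]
So each of the three numbers $e^{s\Sigma_k}$ is at most the sum of the other two. In other words, for all vertices $p,q,u,v$,
\begin{equation}\label{eqptolemy}
e^{s(L(p,q)+L(u,v))}\le e^{s(L(p,u)+L(q,v))}+e^{s(L(p,v)+L(q,u))}.
\end{equation}

Put
\[
D(p,q)=e^{s(L(p,q)-L(o,p)-L(o,q))}\qquad(p,q\in X).
\]
By \eqref{eqptolemy}, $D$ satisfies the Ptolemy inequality. Taking $v=o$ in \eqref{eqptolemy} shows that it also satisfies the triangle inequality. If $m$ is a center of $(o,p,q)$, then Lemma \ref{lemL}(iii) gives
\begin{equation}\label{eqcenter}
D(p,q)\asymp_\times e^{-2sL(o,m)}.
\end{equation}
Here $d(o,m)=\lfloor\gp pqo\rfloor$. By Lemma \ref{lemL}(i) and (ii), there are therefore positive nonincreasing functions $\omega_1,\omega_2$ tending to zero such that
\begin{equation}\label{eqomega}
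\omega_1(\gp pqo)\le D(p,q)\le\omega_2(\gp pqo).
\end{equation}

Let $(p_n)$ and $(q_n)$ be Gromov sequences representing $\xi,\eta\in M$. By \eqref{eqomega} and the triangle inequality, the limit $D(\xi,\eta)=\lim D(p_n,q_n)$ exists and does not depend on the representatives. The triangle and Ptolemy inequalities pass to the limit. By \eqref{eqomega}, $D(\xi,\eta)=0$ exactly when $\xi=\eta$, and $D(\xi_n,\xi)\to0$ exactly when $\gp{\xi_n}\xi o\to\infty$. Thus $D$ is a Ptolemaic metric inducing the topology of $M$.

Finally, the basepoint cancels from cross-ratios:
\[
\frac{D(p,q)D(u,v)}{D(p,u)D(q,v)}=e^{s(L(p,q)+L(u,v)-L(p,u)-L(q,v))}.
\]
The right side is $G$-invariant. Letting the four vertices tend to distinct points of $M$ shows that $D$ is $G$-M\"obius. \qed

\section{Application to quasisymmetry}\label{secmany}

We now vary the speeds. As in the examples of \cite[\S4]{DSU}, the failure of quasisymmetry is detected by comparing distances to a single non-conical point.

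\begin{proof}[Proof of Theorem \ref{thmmany}]
Let $D_1,D_2,\dots$ be any metrics on $M$. It suffices to choose the speeds so that the metric $D$ of Section \ref{secmobius} is quasisymmetrically equivalent to none of them.

Let $\xi$ be neither isolated nor conical, and let $o=z_0,z_1,\dots$ be a geodesic ray to $\xi$. Since $\xi$ is not conical, $h(z_t)\to\infty$. For $\eta\ne\xi$ put $t(\eta)=\lfloor\gp\xi\eta o\rfloor$, so that $t(\eta)\to\infty$ as $\eta\to\xi$. For any choice of speeds, \eqref{eqcenter} and Lemma \ref{lemL} give
\begin{equation}\label{eqray}
D(\xi,\eta)\asymp_\times e^{-2sL(o,z_{t(\eta)})}.
\end{equation}

Since $\xi$ is not isolated, we can choose points $\eta_1,\eta_1',\eta_2,\eta_2',\dots$ of $M\setminus\{\xi\}$ in turn, each sufficiently close to $\xi$, so that the following hold, where $t_k=t(\eta_k)$ and $t_k'=t(\eta_k')$.
\begin{itemize}
\item[(a)] $t_k<t_k'$, and $D_j(\xi,\eta_k)\ge kD_j(\xi,\eta_k')$ for all $j\le k$.
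\item[(b)] The set $H_k$ of depths occurring in the tube of $z_{t_k},\dots,z_{t_k'}$ satisfies $\min H_k>\max H_{k-1}+1$ for $k\ge2$.
\end{itemize}
Put $\alpha_n=1/t_k'$ for $n\in H_k$, and $\alpha_n=1$ for all other $n$. By (b) this is well defined and infinitely many speeds equal $1$, so \eqref{eqspeeds} holds.

By Lemma \ref{lemL}(i), the numbers $L(z_{t_k},z_{t_k'})$ are bounded. By Lemma \ref{lemL}(iii) and \eqref{eqray}, the ratios $D(\xi,\eta_k)/D(\xi,\eta_k')$ are then bounded too. By (a), the corresponding ratios for each $D_j$ tend to infinity. Hence $D$ is not quasisymmetrically equivalent to any $D_j$.
\end{proof}

\end{document}
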